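\documentclass[10pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{{\mathbb R}}

\begin{document}

\title{A short proof of restriction for polynomial surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof of the restriction theorem of Carbery, Kenig and Ziesler for graphs of homogeneous polynomials in $\R^3$ with affine surface measure. The proof applies to every polynomial, and the constant depends only on the degree.
\end{abstract}

\maketitle

\section{Introduction and statement of result}

The Stein--Tomas theorem (\cite{Stein}, \cite{T}) states that the Fourier transform maps $L^{4/3}(\R^3)$ boundedly into $L^2$ of any compact piece of smooth surface whose Gaussian curvature is nowhere zero. When the curvature has zeroes, one can try to keep these exponents by weighting the surface measure, as Sj\"olin \cite{S} did for plane curves. For a graph $\Gamma(\xi)=(\xi,\phi(\xi))$, $\xi\in\R^2$, the affine invariant choice is
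$$d\lambda(\xi)=|K_\phi(\xi)|^{\frac14}\,d\xi,\qquad K_\phi=\det\text{Hess}\;\phi .$$
Early results for this measure are in \cite{KPV}, \cite{CZ} and \cite{CKZ1}.

Carbery, Kenig and Ziesler \cite{CKZ2} proved the $L^{4/3}\to L^2(\lambda)$ estimate when $\phi$ is a homogeneous polynomial. They used a Littlewood--Paley theory adapted to polynomials, Milnor's bound for Betti numbers, and a detailed analysis of a change of variables. Their constant depends on $\phi$, and they raised the problem of making it depend only on the degree. Palle \cite{P} found a more elementary proof, which also covers mixed homogeneous polynomials. It combines Littlewood--Paley theory, local normal forms at the zeroes of $K_\phi$, and oscillatory integral estimates.

For general polynomials two slightly weaker estimates are known. Oberlin \cite{O2} proved the weak type bound $L^{4/3}\to L^{2,\infty}(\lambda)$, uniformly in each degree. Li \cite{L} used decoupling to prove the strong type bound on compact pieces with the weight $|K_\phi|^{\frac14+\epsilon}$, and left open whether $\epsilon$ can be removed for polynomials. Our approach is that of Oberlin, with one further step which yields the strong type.

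\begin{theorem}\label{thm1}
There is an absolute constant $C$ with the following property. If $d\geq 2$ and $\phi:\R^2\to\R$ is a polynomial of degree at most $d$, then
\begin{equation}\label{main}
\left(\int_{\R^2}|\hat f(\xi,\phi(\xi))|^2\,|K_\phi(\xi)|^{\frac14}\,d\xi\right)^{\frac12}\leq C\sqrt{d}\,\|f\|_{\frac43}
\end{equation}
for all $f\in L^{\frac43}(\R^3)$.
\end{theorem}

\noindent
{\bf Remarks:} 1. As usual, \eqref{main} is proved for $f\in L^1\cap L^{4/3}$, and the restriction of $\hat f$ is then defined on $L^{4/3}$ by continuity.

2. Taking $\phi$ homogeneous gives Theorem 1.1 of \cite{CKZ2}, with the uniform constant asked for there.
\medskip

From now on $C$ stands for an absolute constant, not always the same one, and $|E|$ is the Lebesgue measure of $E$. We take $\hat f(v)=\int e^{-ix\cdot v}f(x)\,dx$ and write
$$N=(d-1)^2,\qquad M=10N^{\frac23}.$$

The geometry of the surface enters only through the following inequality, which is proved in Section \ref{section3}.

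\begin{proposition}[Oberlin]\label{prop}
Let $\phi$ be as in Theorem \ref{thm1}. If $A\subset\R^2$ is a bounded Borel set and $E\subset\R^3$ is a Borel set of finite measure, then
\begin{equation}\label{geom}
\int_A\int_A\chi_E\big(\Gamma(\xi)-\Gamma(\eta)\big)\,d\lambda(\eta)\,d\lambda(\xi)\leq M\big(\lambda(A)\,|E|\big)^{\frac23}.
\end{equation}
\end{proposition}

\noindent
{\bf Remark:} Apart from the explicit constant, this is the three-dimensional case of inequality (2) in \cite{O2}, where it is deduced from an estimate in \cite{O1}. We prove it in full, following Oberlin's method. The only outside results needed are the change of variables formula and B\'ezout's theorem in the plane.
\medskip

The proof of Theorem \ref{thm1} runs as follows. The left side of \eqref{geom} equals $\int_E F_A$ for a function $F_A$ whose Fourier transform is the squared modulus of the Fourier extension of $\chi_A$. Oberlin obtains his weak type bound by estimating $\int F_A^2$. We estimate $\int F_AF_B$ for two different sets instead. Since $F_A$ is controlled both in $L^1$ and in weak $L^3$, and $2$ lies strictly between these exponents, we gain a power of the ratio of $\lambda(A)$ and $\lambda(B)$. The gain makes the sum over the level sets of a general function converge. Reaching an endpoint by summing off-diagonal bilinear estimates is a standard device (see, for example, Keel and Tao \cite{KT}). What appears to be new is that \eqref{geom} already supplies such estimates. The surface is never decomposed, and no Littlewood--Paley theory, normal forms or stationary phase are used.

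\section{Proof of Theorem \ref{thm1}}\label{section2}

For a bounded Borel set $A\subset\R^2$, the left side of \eqref{geom} is a measure in $E$ of total mass $\lambda(A)^2$. By Proposition \ref{prop} it is absolutely continuous, and its density $F_A\geq0$ satisfies
\begin{equation}\label{FA}
\int_{\R^3}F_A=\lambda(A)^2,\qquad \int_EF_A\leq M\big(\lambda(A)\,|E|\big)^{\frac23}.
\end{equation}

\begin{lemma}\label{pair}
For bounded Borel sets $A,B\subset\R^2$,
$$\int_{\R^3}F_AF_B\leq CN\lambda(A)^{\frac23}\lambda(B)^{\frac43}.$$
In particular $F_A\in L^2(\R^3)$.
\end{lemma}

\begin{proof}
For $s>0$ let $E_s=\{F_B>s\}$, so that $s|E_s|\leq\int_{E_s}F_B$. The two parts of \eqref{FA}, applied to $B$, give
$$|E_s|\leq\lambda(B)^2\min\{s^{-1},M^3s^{-3}\}.$$
Now apply the second part of \eqref{FA} to $A$:
$$\int F_AF_B=\int_0^\infty\Big(\int_{E_s}F_A\Big)ds
\leq M\lambda(A)^{\frac23}\lambda(B)^{\frac43}\int_0^\infty\min\{s^{-\frac23},M^2s^{-2}\}\,ds.$$
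The last integral equals $4M^{1/2}$, and $M^{3/2}=10^{3/2}N$.
\end{proof}

Define the extension operator
$$Ug(x)=\int_{\R^2}e^{ix\cdot\Gamma(\xi)}g(\xi)\,d\lambda(\xi),\qquad x\in\R^3.$$
By duality, \eqref{main} will follow once we show that
\begin{equation}\label{ext}
\|Ug\|_4^2\leq CN^{\frac12}\|g\|_{L^2(\lambda)}^2
\end{equation}
for all simple Borel functions $g$ with bounded support.

Suppose first that $|g|\leq\chi_A$ and $|h|\leq\chi_B$, with $A$ and $B$ bounded. Push the measure $g(\xi)\overline{g(\eta)}\,d\lambda(\xi)\,d\lambda(\eta)$ forward by the map $(\xi,\eta)\mapsto\Gamma(\xi)-\Gamma(\eta)$. The result has a density $G$ with $|G|\leq F_A$, and
$$|Ug(x)|^2=\int_{\R^3}e^{ix\cdot v}G(v)\,dv.$$
In the same way $h$ gives a density $H$ with $|H|\leq F_B$. Plancherel's theorem and Lemma \ref{pair} yield
\begin{equation}\label{bil}
\|Ug\,Uh\|_2^2=\int|Ug|^2|Uh|^2=(2\pi)^3\int G\overline H\leq CN\lambda(A)^{\frac23}\lambda(B)^{\frac43}.
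\end{equation}

Now let $g$ be any simple Borel function with bounded support. For $k\in{\mathbb Z}$ put
$$A_k=\{2^{k-1}<|g|\leq2^k\},\qquad g_k=g\chi_{A_k},\qquad b_k=4^k\lambda(A_k).$$
Then $g=\sum_kg_k$ is a finite sum, $|g_k|\leq 2^k\chi_{A_k}$, and $\sum_kb_k\leq4\|g\|^2_{L^2(\lambda)}$. By \eqref{bil},
\begin{align*}
\|Ug\|_4^2=\|(Ug)^2\|_2&\leq2\sum_{j\leq k}\|Ug_j\,Ug_k\|_2\\
&\leq CN^{\frac12}\sum_{j\leq k}2^{j+k}\lambda(A_j)^{\frac13}\lambda(A_k)^{\frac23}\\
&=CN^{\frac12}\sum_{j\leq k}2^{-\frac{k-j}{3}}\,b_j^{\frac13}b_k^{\frac23}.
\end{align*}
Since $b_j^{1/3}b_k^{2/3}\leq b_j+b_k$, the last sum is at most $C\sum_kb_k$. This proves \eqref{ext}, and with it Theorem \ref{thm1}. \qed

\section{Proof of Proposition \ref{prop}}\label{section3}

The first lemma is the only place where we use that $\phi$ is a polynomial.

\begin{lemma}\label{bezout}
Suppose that both components of $P:\R^2\to\R^2$ are polynomials of degree at most $d-1$. Then, for every Borel set $Y\subset\R^2$,
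$$\int_{P^{-1}(Y)}|\det DP(\xi)|\,d\xi\leq N|Y|.$$
\end{lemma}

\begin{proof}
By the change of variables formula with multiplicity (\cite{Fe}, 3.2.3), the left side equals
$$\int_Y\#\{\xi\in\R^2\mid P(\xi)=y,\ \det DP(\xi)\neq0\}\,dy.$$
By the inverse function theorem, each point counted here is an isolated solution of $P=y$ in ${\mathbb C}^2$. B\'ezout's theorem (\cite{Fu}, Section 5.3, applied after dividing out any common factor) says that two polynomials of degree at most $d-1$ have at most $(d-1)^2$ isolated common zeroes in ${\mathbb C}^2$.
\end{proof}

Write $w=|K_\phi|^{1/4}$, so that $d\lambda=w\,d\xi$, and let
$$J(\xi,\eta,\zeta)=\big|\det\big(\nabla\phi(\eta)-\nabla\phi(\xi),\,\nabla\phi(\zeta)-\nabla\phi(\xi)\big)\big|.$$
We shall bound an integral of $J$ from below and from above. The lower bound is a determinant inequality of the kind studied in general by Gressman \cite{G}.

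\begin{lemma}\label{det}
Let $\xi\in\R^2$, and let $S\subset\R^2$ be a bounded Borel set on which $w\geq w(\xi)$. Then
$$w(\xi)\,\lambda(S)^3\leq96N\int_S\int_SJ(\xi,\eta,\zeta)\,d\eta\,d\zeta.$$
\end{lemma}

\begin{proof}
We may assume that $w_0=w(\xi)$ and $m=\lambda(S)$ are positive. For $\eta\in S$ set
$$u(\eta)=\frac{\nabla\phi(\eta)-\nabla\phi(\xi)}{w(\eta)},$$
so that
\begin{equation}\label{Ju}
\int_S\int_SJ(\xi,\eta,\zeta)\,d\eta\,d\zeta=\int_S\int_S|\det(u(\eta),u(\zeta))|\,d\lambda(\eta)\,d\lambda(\zeta).
\end{equation}

Let $R$ be a closed rectangle centred at the origin. If $u(\zeta)\in R$, then $\nabla\phi(\zeta)$ lies in $\nabla\phi(\xi)+sR$ for every $s\geq w(\zeta)$. Also $w=3|K_\phi|\int_w^\infty s^{-4}ds$ on $S$. Hence Fubini's theorem and Lemma \ref{bezout}, with $P=\nabla\phi$, give
\begin{equation}\label{rect}
\begin{split}
\lambda\{\zeta\in S\mid u(\zeta)\in R\}
&\leq3\int_{w_0}^\infty s^{-4}\int_{\{\zeta\,\mid\,\nabla\phi(\zeta)\in\nabla\phi(\xi)+sR\}}|K_\phi(\zeta)|\,d\zeta\,ds\\
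&\leq3N|R|\int_{w_0}^\infty s^{-2}\,ds=\frac{3N|R|}{w_0}.
\end{split}
\end{equation}

Let $t>0$ and $p\in\R^2$. The vectors $q$ with $|q|\leq|p|$ and $|\det(p,q)|\leq t$ lie in a rectangle of area $4t$ centred at the origin. Indeed, if $p\neq0$ we may take side $2|p|$ parallel to $p$ and side $2t/|p|$ perpendicular to it, and if $p=0$ any such rectangle will do. We apply \eqref{rect} to this rectangle, with $p=u(\eta)$, and integrate over $\eta\in S$. This handles the pairs with $|u(\zeta)|\leq|u(\eta)|$, and by symmetry
$$(\lambda\times\lambda)\{(\eta,\zeta)\in S\times S\mid|\det(u(\eta),u(\zeta))|\leq t\}\leq\frac{24Nmt}{w_0}.$$
For $t=w_0m/(48N)$ the right side is $m^2/2$, half the measure of $S\times S$. So the integral in \eqref{Ju} is at least $tm^2/2=w_0m^3/(96N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
For $\xi\in A$ let
$$S_\xi=\{\eta\in A\mid w(\eta)\geq w(\xi),\ \Gamma(\xi)-\Gamma(\eta)\in E\}.$$
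Integrating Lemma \ref{det} in $\xi$, we find
$$\int_A\lambda(S_\xi)^3\,d\lambda(\xi)\leq96N\iiint\chi_E\big(\Gamma(\xi)-\Gamma(\eta)\big)\chi_E\big(\Gamma(\xi)-\Gamma(\zeta)\big)J\,d\xi\,d\eta\,d\zeta.$$
Substitute $\eta=\xi-a$ and $\zeta=\xi-b$. For fixed $a,b\in\R^2$, the map
$$P_{a,b}(\xi)=\big(\phi(\xi)-\phi(\xi-a),\,\phi(\xi)-\phi(\xi-b)\big)$$
has components of degree at most $d-1$, and $|\det DP_{a,b}(\xi)|=J(\xi,\xi-a,\xi-b)$. If $E^a=\{\tau\in\R\mid(a,\tau)\in E\}$ denotes the slice of $E$ over $a$, then by Lemma \ref{bezout} the triple integral equals
$$\iint\Big(\int_{P_{a,b}^{-1}(E^a\times E^b)}|\det DP_{a,b}|\,d\xi\Big)da\,db\leq N\iint|E^a|\,|E^b|\,da\,db=N|E|^2.$$
H\"older's inequality now gives
$$\int_A\lambda(S_\xi)\,d\lambda(\xi)\leq\lambda(A)^{\frac23}\big(96N^2|E|^2\big)^{\frac13}\leq\frac M2\big(\lambda(A)\,|E|\big)^{\frac23}.$$
The left side is the contribution to \eqref{geom} of the pairs with $w(\eta)\geq w(\xi)$. Exchanging $\xi$ and $\eta$, and replacing $E$ by $-E$, gives the same bound for the remaining pairs.
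\end{proof}

\end{document}
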